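\documentclass[a4paper,12pt,reqno]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{\bfseries\Large Zeros of orthogonal polynomials of a multiplicative chaos measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the local statistics of the zeros of orthogonal polynomials for a class of measures that are singular at every scale. Suppose that a regular measure coincides on an interval with a Gaussian multiplicative chaos of parameter $\gamma>0$, multiplied by a positive continuous function. We prove that, for almost every realization of the chaos, the zeros in this interval follow the $\Sine$ statistics of random matrix theory, with $\beta=4/\gamma^2$. In particular, their gaps have the GSE, GUE and GOE distributions for $\gamma=1$, $\sqrt2$ and $2$. The limit does not depend on the smooth part of the covariance, on the continuous factor, or on the rest of the measure. For $\gamma>\sqrt2$ the chaos is the dual, atomic one. In this range we also find the Verblunsky coefficients of the chaos on the unit circle, which extends a theorem of Chhaibi and Najnudel to $\beta<2$.
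\end{abstract}

\section{Introduction}

Throughout, $\mu$ is a finite positive Borel measure on $\R$ whose support $S$ is compact and infinite. We write $p_n(x)=\kappa_nx^n+\cdots$, $\kappa_n>0$, for its orthonormal polynomials, $x_{1,n}<\dots<x_{n,n}$ for the zeros of $p_n$, and
\[
K_n(z,w)=\sum_{j=0}^{n-1}p_j(z)p_j(w)
\]
for the Christoffel--Darboux kernel. The measure is \emph{regular} if $\kappa_n^{1/n}\to1/\operatorname{cap}(S)$, see \cite{ST}. In the interior of $S$ the equilibrium measure has a positive analytic density $\omega_S$. The zeros of a regular measure are distributed according to the equilibrium measure, so their natural magnification around an interior point $x$ is
\[
\Xi_n(x)=\Big\{\frac{x_{j,n}-x}{r_n(x)}:1\le j\le n\Big\},\qquad r_n(x)=\frac1{n\,\omega_S(x)} .
\]

Much work has gone into reading off $\Xi_n(x)$ from the behavior of $\mu$ near $x$. If $\mu$ is regular and has a positive continuous density there, then consecutive points of $\Xi_n(x)$ are asymptotically at distance one. This \emph{clock spacing} is due to Levin and Lubinsky \cite{LL} for an interval, and to Simon \cite{Si2} and Totik \cite{To2} for general sets. Baricz and Danka \cite{BD} showed for generalized Jacobi weights that a singularity $|x-x_0|^\lambda$ replaces the clock by the zeros of a combination of two Bessel functions, and Danka \cite{Da} found the limit kernel for regular measures. Eichinger, Luki\'c and Woracek \cite{ELW} then described the limit at every point where $\mu$ has a unique tangent measure other than a point mass. Periodic families of limit kernels for certain fractals appear in \cite{EKLY}. For doubling measures, which need not have a unique tangent measure anywhere, Mastroianni and Totik \cite{MT} and Varga \cite{Va} proved that the gaps of $\Xi_n(x)$ are bounded above and below.

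Quite different behavior is known when one prescribes the recurrence coefficients instead of the measure. Independent random coefficients whose fluctuations decay like $n^{-1/2}$ lead to the bulk limit $\Sine$ of the $\beta$-ensembles \cite{KS,KVV,Na}. Chhaibi and Najnudel \cite{CN} discovered that for one exactly solvable choice of coefficients on the unit circle, with $\beta\ge2$, the measure is a Gaussian multiplicative chaos. These results rest on the independence of the coefficients, which cannot be expected to survive when the measure is multiplied by a weight or modified elsewhere.

Our purpose is to show that random matrix statistics, like clock spacing, are decided by the local structure of the measure. The measures in question have to be singular, since by a theorem of Eichinger, Luki\'c and Simanek \cite{ELS} the zeros are asymptotically equally spaced near almost every point where $\mu'>0$.

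Let $U$ be an open interval and let $X$ be a centered Gaussian field on $U$ with covariance
\begin{equation}\label{cov}
\E X(x)X(y)=-\log|x-y|+q(x,y),\qquad q\in C^2(U\times U).
\end{equation}
Fix $\gamma>0$ and put
\[
\beta=4/\gamma^2 .
\]
For $\gamma<\sqrt2$ the \emph{chaos} $M_\gamma$ is the limit in probability of $\exp(\gamma X_\varepsilon-\frac{\gamma^2}2\E X_\varepsilon^2)\,dx$, where $X_\varepsilon$ is a mollification of $X$. For $\gamma=\sqrt2$ one inserts the factor $\sqrt{\log(1/\varepsilon)}$. The usual constructions of these measures agree up to deterministic constants, see \cite{RV,DRSV,JSW,Po}. For $\gamma>\sqrt2$ we take the dual chaos of Barral, Jin, Rhodes and Vargas \cite{BJRV}. This is $M_\gamma=\sum_iu_i\delta_{y_i}$, where, given $X$, the points $(y_i,u_i)$ form a Poisson process of intensity $M_{2/\gamma}(dy)\,u^{-1-\beta/2}du$ on $U\times(0,\infty)$. Equivalently, with a constant $c>0$,
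\begin{equation}\label{dual}
\E\Big[e^{-\int f\,dM_\gamma}\,\Big|\,X\Big]=\exp\Big(-c\int f^{\beta/2}\,dM_{2/\gamma}\Big),\qquad f\ge0 .
\end{equation}
In all cases $M_\gamma$ is almost surely singular and charges every subinterval of $U$.

We normalize the $\Sine$ process of Valk\'o and Vir\'ag \cite{VV1} to have intensity one. Configurations of points are regarded as counting measures with the vague topology, and $\Rightarrow$ denotes convergence in distribution. The main result is as follows.

\begin{theorem}\label{main}
Let $\gamma>0$. Almost every realization of $M_\gamma$ has the following property. Let $\mu$ be any regular measure such that
\[
d\mu=w\,dM_\gamma\quad\text{on an open interval }V\subset U,
\]
where $w$ is positive and continuous on $V$, and let $J\subset V$ be a compact interval.

(a) If $x$ is uniformly distributed on $J$, then $\Xi_n(x)\Rightarrow\Sine$.

(b) The empirical distribution of the normalized gaps
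\[
n\,\omega_S(x_{j,n})\,(x_{j+1,n}-x_{j,n}),\qquad x_{j,n}\in J,
\]
converges weakly to the gap distribution of $\Sine$.

If $S\subset U$ is a finite union of intervals and $\mu$ is the restriction of $wM_\gamma$ to $S$, with $w$ positive and continuous on $S$, then $\mu$ is automatically regular.
\end{theorem}

In (a) the measure is fixed and only $x$ is random. Thus a single realization of critical chaos on $[-1,1]$ gives a sequence of orthogonal polynomials whose zeros obey the GUE gap law as $n\to\infty$. Clock spacing is the formal limit $\gamma\to0$. The weight $w$ and the part of $\mu$ outside $V$ may depend on the field in any way. We know of no earlier theorem that derives random matrix statistics of the zeros from a local hypothesis on the measure.

The proof uses the averaging over $x$ in an essential way. We expect the following statement at a fixed point, in the presence of an algebraic singularity, but we do not prove it.

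\begin{conjecture}
Let $[-1,1]\subset U$, $x_0\in(-1,1)$, $\lambda\ge0$, and let $d\mu=w(x)|x-x_0|^\lambda dM_\gamma$ on $S=[-1,1]$, where $w$ is deterministic, positive and continuous. Then the random configuration $\Xi_n(x_0)$ has a limit in distribution that depends only on $\gamma$ and $\lambda$, and for $\lambda=0$ this limit is $\Sine$.
\end{conjecture}

Two ingredients of the proof are of independent interest. The first concerns the \emph{circle chaos}, that is, $M_\gamma$ for the field on the unit circle $\T$ with covariance $-\log|z-z'|$. Consider independent, rotation invariant random variables $\alpha_0,\alpha_1,\dots$ in the unit disk with
\begin{equation}\label{verb}
|\alpha_j|^2\sim\operatorname{Beta}\big(1,\beta(j+1)/2\big).
\end{equation}
The theorem of Chhaibi and Najnudel \cite{CN} states that for $\beta\ge2$ the Verblunsky coefficients of the normalized circle chaos $M_\gamma/M_\gamma(\T)$ have this law. They left the range $\beta<2$ open, and we settle it.

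\begin{theorem}\label{atomic}
Let $0<\beta<2$. The Verblunsky coefficients of the normalized circle chaos $M_\gamma/M_\gamma(\T)$, $\gamma=2/\sqrt\beta$, are independent, rotation invariant and distributed according to \eqref{verb}.
\end{theorem}

The second ingredient is deterministic. Write $I(x,r)=[x-r,x+r]$ and $\psi(t)=\max(1-|t|,0)$. The \emph{blow-up} of $\mu$ is
\[
\mu_{x,r}(A)=\frac{\mu(x+rA)}{c_{x,r}},\qquad c_{x,r}=\int\psi\Big(\frac{t-x}r\Big)d\mu(t).
\]
Let $V\subset S$ be an open interval. We say that $\mu$ is \emph{doubling in the mean} on $V$ if
\begin{equation}\label{dm}
\limsup_{r\to0}\int_J\log^4\frac{\mu(I(x,2r))}{\mu(I(x,r))}\,dx<\infty
\end{equation}
for every compact interval $J\subset V$. Borrowing a word from fractal geometry \cite{Ho}, we call a random measure $\nu$ with full support the \emph{scenery} of $\mu$ on $V$ if, for every such $J$ and $x$ uniform on $J$, we have $\mu_{x,r}\Rightarrow\nu$ in the vague topology as $r\to0$.

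Let $\B_a(\nu)$ be the space of entire functions $f\in L^2(\nu)$ such that $|f(z)|\le C_\varepsilon e^{a|\im z|+\varepsilon|z|}$ for every $\varepsilon>0$. Finally, put
\[
k_{n,x}(z,w)=c_{x,r}\,K_n(x+rz,x+rw),\qquad r=r_n(x).
\]
All our reproducing kernels are written so as to be analytic in both variables.

\begin{theorem}\label{kernel}
Let $\mu$ be regular. Suppose that on $V$ it is doubling in the mean and has scenery $\nu$. Then almost surely $\B_\pi(\nu)$ is a Hilbert space with a reproducing kernel $k^\nu$. If $x$ is uniformly distributed on a compact interval $J\subset V$, then $k_{n,x}\Rightarrow k^\nu$ in the topology of locally uniform convergence on $\C^2$.
\end{theorem}

\begin{remark}
Describing universality limits by spaces of entire functions goes back to Lubinsky \cite{Lu}, and the continuous dependence of such spaces on the measure is the central idea of \cite{ELW}. However, the kernel determines the zeros only up to one real parameter, a phase. It is this parameter that produces the arithmetic dependence on $x_0$ in \cite{BD}. We never compute the phase. We show that the ergodicity of $\Sine$ makes it irrelevant, adapting Furstenberg's argument for the unique ergodicity of circle extensions \cite{Fu}.
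\end{remark}

Section \ref{s2} contains the asymptotics of the kernels and the proof of Theorem \ref{kernel}. In Section \ref{s3} we check its hypotheses for chaos measures. Theorem \ref{main} is proved in Section \ref{s4}, and Theorem \ref{atomic} in Section \ref{s5}.

\section{Asymptotics for the kernels}\label{s2}

We treat a trigonometric version at the same time, and call it the \emph{circle case}. There $\mu$ is a probability measure on $\T$, written in the angle variable, whose Verblunsky coefficients tend to zero. The index $n$ is odd, $K_n$ is the reproducing kernel of the trigonometric polynomials of degree at most $(n-1)/2$, and $r_n(x)=2\pi/n$. In forming $\mu_{x,r}$ we use the period centered at $x$. Theorem \ref{kernel} will be proved in this case too.

\subsection{The limit spaces}

Put $\ell=1/100$. A measure $\nu$ on $\R$ is \emph{$A$-tempered on $[-L,L]$} if
\begin{equation}\label{temp}
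|\log\nu(I(t,\ell))|\le A(1+|t|)^{1/2},\qquad |t|\le L .
\end{equation}
It is \emph{tempered} if this holds on all of $\R$ for some $A$. If $\nu_n\to\nu$ vaguely and $\nu_n$ is $A$-tempered on $[-L_n,L_n]$ with $L_n\to\infty$, then $\nu$ is tempered.

For $\eta>0$ we use the classical multiplier
\[
\phi_\eta(z)=\prod_{j\ge1}\frac{\sin(\eta c_jz)}{\eta c_jz},\qquad c_j=\tfrac14j^{-4/3}.
\]
We have $\sum c_j<1$, and for real $t$ at least $\lfloor(\eta|t|/4e)^{3/4}\rfloor$ factors have modulus at most $1/e$. Hence, for $z\in\C$ and $t,y\in\R$,
\begin{equation}\label{phi}
|\phi_\eta(z)|\le e^{\eta|\im z|},\qquad \phi_\eta(iy)\ge1,\qquad |\phi_\eta(t)|\le C_\eta e^{-|t|^{2/3}} .
\end{equation}
Also $\phi_\eta\to1$ pointwise as $\eta\to0$.

\begin{lemma}\label{growth}
Let $0<a\le4$, $0<\eta\le1/4$, $L\ge8$, and let $\nu$ be $A$-tempered on $[-L,L]$. Suppose that $F$ is analytic on the square $Q=\{|\re z|\le L,\ |\im z|\le L\}$ and that
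\[
\int_{[-L,L]}|F|^2d\nu\le1,\qquad |F(z)|\le e^{a|\im z|+\eta L/8}\quad(z\in Q).
\]
Then, with a constant $C$ depending only on $A$ and $\eta$,
\begin{equation}\label{gr}
|F(t+iy)|\le Ce^{A|t|^{1/2}+(a+3\eta)|y|},\qquad |t|\le L/2,\quad |y|\le L .
\end{equation}
\end{lemma}

\begin{proof}
Fix $t_0$ with $|t_0|\le L/2$, put $b=a+3\eta<5$, and let
\[
G(z)=F(z)\,\phi_\eta(z-t_0)\,e^{-\eta(z-t_0)^2/L}.
\]
For $z=t+iy\in Q$ we have
\[
|G(z)|e^{-b|y|}\le\exp\big(-\eta|y|+\eta L/8-\eta(t-t_0)^2/L\big).
\]
The right side is at most $1$ if $|y|=L$ or $|t|\ge7L/8$. Let $\Lambda=\max_{[-L,L]}|G|$. The maximum principle, applied to $G(z)e^{\pm ibz}$ on the upper and lower halves of $Q$, gives $|G(z)|\le\max(1,\Lambda)e^{b|y|}$ on $Q$.

Suppose that $\Lambda>1$. Then $\Lambda$ is attained at a point $t_1$ with $|t_1|<7L/8$. Cauchy's estimate on disks of radius $1/5$ gives $|G'|\le5e\Lambda$ on $I(t_1,\ell)$, so $|G|\ge\Lambda/2$ there. By \eqref{temp} and \eqref{phi},
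\[
\tfrac14\Lambda^2e^{-A(1+|t_1|)^{1/2}}\le\int_{I(t_1,\ell)}|G|^2d\nu\le Ce^{-2|t_1-t_0|^{2/3}} .
\]
Since $(1+|t_1|)^{1/2}\le1+|t_0|^{1/2}+|t_1-t_0|^{1/2}$, it follows that $\Lambda\le Ce^{A|t_0|^{1/2}}$. Finally, $|F(t_0+iy)|\le|G(t_0+iy)|$ by \eqref{phi}.
\end{proof}

Let $\nu$ be tempered and $0<a\le4$. Letting $L\to\infty$, we see that \eqref{gr} holds on all of $\C$, for every $\eta$, for each $F$ in the unit ball of $\B_a(\nu)$. Therefore $\B_a(\nu)$ is a closed subspace of $L^2(\nu)$ with a reproducing kernel $k_a^\nu$. It contains $\phi_\eta$ for small $\eta$, so
\begin{equation}\label{pos}
k_a^\nu(z,\bar z)>0,\qquad z\in\C .
\end{equation}
We write $k^\nu=k_\pi^\nu$. We call $\nu$ \emph{admissible} if it is tempered and $\bigcup_{a<\pi}\B_a(\nu)$ is dense in $\B_\pi(\nu)$.

Let $\mathcal S$ be the class of entire functions of exponential type less than $\pi$ that are $O(e^{-|t|^{2/3}/2})$ on $\R$. If $f\in\B_a(\nu)$ with $a<\pi$, then $f\phi_\eta\in\mathcal S$ for small $\eta$, and $f\phi_\eta\to f$ in $L^2(\nu)$ by dominated convergence. So $\mathcal S$ is dense in $\B_\pi(\nu)$ when $\nu$ is admissible.

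\subsection{The limit at a point}

In the next statement $n$ may run through any subsequence.

\begin{proposition}\label{local}
Let $\mu$ be regular, or as in the circle case, and let $x_n\to x_*\in\operatorname{int}S$. Put $r_n=r_n(x_n)$ and $\nu_n=\mu_{x_n,r_n}$. Suppose that $\nu_n$ converges vaguely to an admissible measure $\nu$, and that for some $A,\delta>0$ and all large $n$ the measure $\nu_n$ is $A$-tempered on $[-\delta n,\delta n]$. Then $k_{n,x_n}\to k^\nu$ locally uniformly on $\C^2$.
\end{proposition}

\begin{proof}
Let $\mathcal H_n$ consist of the functions $F(z)=P(x_n+r_nz)$, where $P$ is in the space reproduced by $K_n$. With the norm $\|\cdot\|_n$ of $L^2(\nu_n)$, its reproducing kernel is $k_n=k_{n,x_n}$.

\emph{Step 1: compactness.} We claim that for each $a\in(\pi,4]$ there are $\delta'\in(0,\delta)$ and $\varepsilon_n\to0$ such that
\begin{equation}\label{apriori}
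|F(z)|\le\|F\|_n\,e^{a|\im z|+\varepsilon_nn},\qquad F\in\mathcal H_n,\quad |\re z|,|\im z|\le\delta'n .
\end{equation}
Let $g_S$ be the Green function of $\overline\C\setminus S$ with pole at infinity. Regularity implies $|P(z)|\le e^{ng_S(z)+o(n)}\|P\|_{L^2(\mu)}$ uniformly for $\deg P<n$ and $z$ near $x_*$, see \cite[Theorem 3.2.1]{ST}. Moreover $g_S(z)=(\pi\omega_S(x_*)+o(1))|\im z|$ as $z\to x_*$, and $\|P\|^2_{L^2(\mu)}\le\mu(\R)\|F\|_n^2$. This gives \eqref{apriori}. In the circle case the Szeg\H o recursion shows that the first $n$ orthonormal polynomials are bounded by $e^{o(n)}$ on $\T$. Then \eqref{apriori} follows from the bound $e^{d|\im\theta|}\max_\R|P|$ for a trigonometric polynomial $P$ of degree $d$.

Lemma \ref{growth} with $L=\delta'n$ now applies for every $a$ and $\eta$ once $n$ is large. Thus any sequence $F_n\in\mathcal H_n$ with bounded norms is a normal family. Each of its limit points $f$ belongs to $\B_\pi(\nu)$, and $\|f\|_{L^2(\nu)}\le\liminf\|F_n\|_n$ along the corresponding subsequence. In particular the kernels $k_n$ are locally bounded.

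\emph{Step 2: approximation.} Let $f\in\mathcal S$ have type $a<\pi$. We construct $F_n\in\mathcal H_n$ such that $F_n\to f$ locally uniformly on $\R$ and, for some $c,C,\delta'>0$,
\begin{equation}\label{tails}
|F_n(t)|\le
\begin{cases}
Ce^{-c|t|^{2/3}},&|t|\le\delta'n,\\
Ce^{-cn^{2/3}},&|t|>\delta'n,\ t\in\operatorname{supp}\nu_n .
\end{cases}
\end{equation}
In the circle case take $F_n(t)=\sum_{m\in\mathbb Z}f(t+mn)$. It lies in $\mathcal H_n$ for large $n$ by Poisson summation.

On the line, choose $\varepsilon>0$ with $a<(1-\varepsilon)\pi$. By Totik's theorem on the sharpness of Bernstein's inequality \cite[Theorem 3.3]{To1}, there is a real polynomial $T$, of some degree $N$, with
\[
|T|\le1\ \text{ on }S,\qquad |T'(x_*)|\ge(1-\varepsilon)\pi N\omega_S(x_*).
\]
Necessarily $|T(x_*)|<1$. So $\theta(x)=\arccos T(x)$ is smooth near $x_*$, and $|\theta'(x_*)|\ge|T'(x_*)|$. Put $\lambda_n=1/(r_n\theta'(x_n))$ and
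\[
Q_n(\theta)=\sum_{m\in\mathbb Z}\sum_{\pm}f\big(\lambda_n(\pm\theta-\theta(x_n)+2\pi m)\big).
\]
These functions are uniformly bounded. By Poisson summation, $Q_n$ is an even trigonometric polynomial of degree at most $a|\lambda_n|$. Hence $Q_n(\theta(x))$ is a polynomial in $x$ of degree at most $Na|\lambda_n|$, which is less than $(1-3\eta)n$ for some $\eta>0$ and all large $n$. With $D=\operatorname{diam}S$, let
\[
P_n(x)=Q_n(\theta(x))\Big(1-\frac{(x-x_n)^2}{D^2}\Big)^{\lfloor\eta n\rfloor},\qquad F_n(t)=P_n(x_n+r_nt).
\]
Then $F_n\in\mathcal H_n$. For $|t|\le\delta'n$ with $\delta'$ small, the term of $Q_n$ with $m=0$ and the plus sign is $f\big(t(1+O(|t|/n))\big)$, and the others add up to $O(e^{-cn^{2/3}})$. The second factor of $P_n$ tends to $1$ for bounded $t$, is at most $1$ on $S$, and is at most $e^{-cn}$ at the points of $S$ with $|t|>\delta'n$. This proves the convergence and \eqref{tails}.

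The measure $\nu_n([-\delta n,\delta n])$ is a fraction of $\nu_n(\R)$ that is bounded below, so \eqref{temp} gives $\nu_n(\R)\le e^{C\sqrt n}$. Together with \eqref{temp}, \eqref{tails} and vague convergence, this yields $\|F_n\|_n\to\|f\|_{L^2(\nu)}$.

\emph{Step 3: identification.} Fix $s\in\R$ and let $h$ be a limit point of $k_n(\cdot,s)$. Since $\|k_n(\cdot,s)\|_n^2=k_n(s,s)$, Step 1 gives $h\in\B_\pi(\nu)$ and $\|h\|^2\le h(s)$. Passing to the limit in $|F_n(s)|^2\le k_n(s,s)\|F_n\|_n^2$, we get $|f(s)|^2\le h(s)\|f\|^2$ for all $f\in\mathcal S$. By density, $k^\nu(s,s)\le h(s)$. Therefore
\[
\|h-k^\nu(\cdot,s)\|^2=\|h\|^2-2h(s)+k^\nu(s,s)\le0 .
\]
So $k_n(\cdot,s)\to k^\nu(\cdot,s)$ for every real $s$, and Vitali's theorem completes the proof.
\end{proof}

For $d\mu=w(x)|x-x_0|^\lambda dx$ near $x_0$, with $w$ positive and continuous, the limit measure at $x_0$ is a multiple of $|t|^\lambda dt$, and one recovers the Bessel kernel of \cite{Da}.

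\subsection{The limit at a typical point}

\begin{lemma}\label{tight}
Let $\mu$ be doubling in the mean on $V$, and let $J\subset V$ be a compact interval. There is $\delta>0$ with the following property. For every $\varepsilon>0$ there is $A$ such that, for all large $n$, the measure $\mu_{x,r_n(x)}$ is $A$-tempered on $[-\delta n,\delta n]$ for all $x\in J$ outside a set of length $\varepsilon$.
\end{lemma}

\begin{proof}
Choose $d>0$ such that the closed $d$-neighbourhood $J'$ of $J$ lies in $V$. The integral in \eqref{dm}, taken over $J'$, is bounded for all $r>0$, because $\mu$ is finite and $V\subset S$. Let $\rho=c/n$, where $c$ is so small that $2\rho\le\ell r_n(x)$ on $J$, and put $m(y)=\mu(I(y,\rho))$.

Let $j$ be an integer with $|j|\rho\le d$, and let $p$ be the least integer with $2^p\ge|j|+1$. Then
\[
\Big|\log\frac{m(x+j\rho)}{m(x)}\Big|\le\max_{y\in\{x,\,x+j\rho\}}\log\frac{\mu(I(y,2^p\rho))}{\mu(I(y,\rho))} .
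\]
The last logarithm is a sum of $p$ terms of the kind appearing in \eqref{dm}. So the left side has $L^4(J)$ norm at most $C\log(2+|j|)$. By Chebyshev's inequality, the set of $x\in J$ at which it exceeds $A_0(1+|j|)^{1/2}$ for some such $j$ has length at most
\[
CA_0^{-4}\sum_j\frac{\log^4(2+|j|)}{(1+|j|)^2}\le C'A_0^{-4}.
\]
Let $x$ be outside this set. Each interval $x+r_n(x)I(t,\ell)$ contains one of the intervals $I(x+j\rho,\rho)$ and is covered by boundedly many of them, all with $|j|\le C(1+|t|)$. Likewise $c_{x,r_n(x)}$ lies between $m(x)/2$ and a sum of terms $m(x+j\rho)$ with $|j|\le C$. This gives \eqref{temp} for $|t|\le\delta n$, if $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
The map $(\nu,c)\mapsto\nu_{0,c}$ is continuous at measures of full support, and $(\mu_{x,r})_{0,c}=\mu_{x,cr}$. Hence the law of the scenery is invariant under dilations. Since the blow-ups converge on every subinterval of $J$, we have $(x,\mu_{x,1/n})\Rightarrow(x,\nu)$ with $\nu$ independent of $x$. Dilating by the continuous factor $nr_n(x)$, we obtain
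\[
(x,\nu_n)\Rightarrow(x,\nu),\qquad \nu_n=\mu_{x,r_n(x)} .
\]
Let $A_n$ be the least integer $A$ for which $\nu_n$ is $A$-tempered on $[-\delta n,\delta n]$. By Lemma \ref{tight} the variables $A_n$ are tight. So every subsequence has a further subsequence along which $(x,\nu_n,A_n)$ converges in distribution. By Skorokhod's theorem we may realize these triples as $(x_n,\nu_n,A_n)$, converging almost surely. In particular $\nu$ is almost surely tempered. The theorem will follow from Proposition \ref{local} once we know that $\nu$ is almost surely admissible.

Let $D(\nu)$ be the set of $a\in(0,4]$ for which $\bigcup_{a'<a}\B_{a'}(\nu)$ is not dense in $\B_a(\nu)$. The orthogonal complements belonging to different $a$ are mutually orthogonal in the separable space $L^2(\nu)$, so $D(\nu)$ is countable. We have $a\in D(\nu)$ exactly when $k_a^\nu(s,s)>\sup_{a'<a}k_{a'}^\nu(s,s)$ for some rational $s$. This is a Borel condition on $(a,\nu)$, since Lemma \ref{growth} makes $k_a^\nu(s,s)$ upper semicontinuous on the $A$-tempered measures, for each $A$. The substitution $f\mapsto f(c\,\cdot)$ identifies $\B_a(\nu)$ with $\B_{ca}(\nu_{0,c})$. By dilation invariance, $\mathbb P(a\in D(\nu))$ therefore does not depend on $a$. Fubini's theorem shows that it is zero.
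\end{proof}

\section{Blow-ups of the chaos}\label{s3}

\begin{proposition}\label{chaos}
For each $\gamma>0$ there is a random measure $\nu_\gamma$ with the following property. For every field satisfying \eqref{cov}, almost surely, $M_\gamma$ is doubling in the mean on $U$ and has scenery $\nu_\gamma$ there. The same then holds for $wM_\gamma$ on $V$, for every open interval $V\subset U$ and every positive continuous $w$ on $V$.
\end{proposition}

\begin{proof}
We test convergence of blow-ups on functions
\[
G(\nu)=H\Big(\int f_1\,d\nu,\dots,\int f_m\,d\nu\Big),
\]
where $H$ is Lipschitz with compact support and the $f_i\ge0$ are continuous and supported in some $[-L,L]$, $L\ge1$. Countably many such functions determine convergence in distribution. If a measure is multiplied by a density whose logarithm oscillates by at most $\varepsilon$ on $I(x,Lr)$, then $G$ of its blow-up changes by at most $C\varepsilon$. Hence a positive continuous factor affects neither the scenery nor \eqref{dm}. This proves the last assertion.

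\emph{Step 1: a reference field.} Junnila, Saksman and Webb \cite[Theorem A]{JSW} proved that two fields satisfying \eqref{cov} can be coupled so that their difference is continuous on a given relatively compact subinterval. For $\gamma\le\sqrt2$ the two chaos measures then differ there by a positive continuous factor. The same can be arranged for $\gamma>\sqrt2$, because by \eqref{dual} multiplying $M_{2/\gamma}$ by $v$ amounts to multiplying $M_\gamma$ by $v^{2/\beta}$. So it suffices to treat one field on $\R$.

Let $\varrho$ be a smooth, even, positive definite function supported in $[-1,1]$, with $\varrho(0)=1$. Take $X=\lim_{t\to\infty}X_t$, where
\[
\E X_t(x)X_s(y)=\int_0^{\min(t,s)}\varrho(e^v(x-y))\,dv .
\]
This field satisfies \eqref{cov} with a smooth $q$. Its chaos $M$ has the following properties.
\begin{itemize}
\item[(i)] $M$ is stationary, and its restrictions to sets at distance greater than $1$ are independent.
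\item[(ii)] For each bounded interval $I$, the variable $\log M(I)$ has moments of all orders.
\item[(iii)] For each $t$ we have $M=e^{\gamma X_t}M^t$, where $M^t$ is independent of $X_t$ and $M^t(e^{-t}\,\cdot)$ has the law of a deterministic multiple of $M$.
\end{itemize}
For $\gamma\le\sqrt2$, properties (i) and (iii) follow from the construction. Property (ii) follows from the finiteness of $\E M(I)^p$ for all real $p<1$, see \cite{RV,DRSV}. For $\gamma>\sqrt2$ they are inherited from $M_{2/\gamma}$ through \eqref{dual}. Indeed, $(2/\gamma)(2/\beta)=\gamma$, and $M(I)$ is $M_{2/\gamma}(I)^{2/\beta}$ times an independent positive stable variable. We also note that
\begin{equation}\label{deriv}
|\E X_t'(x)X_t'(y)|\le C\min\big(e^{2t},|x-y|^{-2}\big).
\end{equation}

\emph{Step 2: doubling in the mean.} Let $r=e^{-t}$. By (iii),
\[
\log\frac{M(I(x,2r))}{M(I(x,r))}\le\gamma\int_{I(x,2r)}|X_t'|+D_t(x),\qquad D_t(x)=\log\frac{M^t(I(x,2r))}{M^t(I(x,r))} .
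\]
By H\"older's inequality, the integral in \eqref{dm} is at most
\[
C\int_{J'}(rX_t'(x))^4dx+C\int_JD_t(x)^4dx,
\]
where $J'$ is a fixed larger interval. Both integrals have bounded mean and variance $O(r)$. For the first this follows from \eqref{deriv} and Wick's formula. For the second, the law of $D_t(x)$ does not depend on $t$ or $x$ and has all moments, and values at distance greater than $5r$ are independent. By the Borel--Cantelli lemma, \eqref{dm} holds almost surely along $r=2^{-m}$. For other $r$ the doubling ratio is at most the product of two such dyadic ratios.

\emph{Step 3: the scenery.} By (iii), $M_{0,r}$ has the law of the normalization of $e^{\gamma R_t}M'$. Here $M'$ is a copy of $M$ that is independent of $R_t(s)=X_t(rs)-X_t(0)$. The quantity
\[
\E(R_t(s)-R_t(s'))^2=2\int_0^t\big(1-\varrho(e^{-v}(s-s'))\big)dv
\]
increases to a limit that is at most $C(s-s')^2$. So $R_t$ converges in distribution, locally uniformly, to a continuous Gaussian process $R$. Thus $M_{0,r}\Rightarrow\nu_\gamma$, where $\nu_\gamma$ is the normalization of $e^{\gamma R}M'$. It has full support.

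By \eqref{deriv}, the oscillation of $X_{t/2}$ on $I(x,Lr)$ has mean $O(\sqrt r)$. Hence
\[
\E\big|G(M_{x,r})-G(M^{t/2}_{x,r})\big|\le C\sqrt r .
\]
The process $x\mapsto G(M_{x,r}^{t/2})$ is bounded and stationary, and has range of dependence $O(\sqrt r)$. Its average over $J$ therefore has variance $O(\sqrt r)$, and
\[
\E\Big|\frac1{|J|}\int_JG(M_{x,r})\,dx-\E G(M_{0,r})\Big|\le Cr^{1/4}.
\]
This is summable along $r_m=m^{-8}$. So almost surely, for all $J$ with rational endpoints and hence for all $J$, we have $M_{x,r_m}\Rightarrow\nu_\gamma$ for $x$ uniform on $J$. Since $r_{m+1}/r_m\to1$ and dilation is continuous, the same holds as $r\to0$.
\end{proof}

\section{Zeros on an interval of chaos}\label{s4}

We need two facts about $\Sine$. Recall that the circular $\beta$-ensemble $\mathrm C\beta\mathrm E_n$ consists of $n$ points of $\T$ with density proportional to $\prod_{i<j}|z_i-z_j|^\beta$.

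First, the arguments of these points, multiplied by $n/2\pi$, converge in distribution to $\Sine$. The limit was constructed in \cite{KS} and identified in \cite{Na,VV2}.

Second, $\Sine$ is ergodic under translations. Indeed, Erbar, Huesmann and Lebl\'e \cite{EHL} proved for every $\beta>0$ that it is the unique minimizer, among stationary point processes, of the free energy of Lebl\'e and Serfaty \cite{LS}. That functional is affine, so its unique minimizer is an extreme point.

\subsection{From kernels to zeros}

The following is a form of the standard phase function of a de Branges space \cite{dB}. Write $f^\sharp(z)=\overline{f(\bar z)}$. Let $\mathcal W$ be the class of antisymmetric entire functions $W(z,w)$, real on $\R^2$, such that
\[
\im W(z,\bar z)>0\quad(\im z>0),\qquad \partial_zW(t,t)>0\quad(t\in\R),
\]
and such that, with $E(z)=W(z,-i)$,
\begin{equation}\label{pl}
W(i,-i)\,W(z,w)=E^\sharp(z)E(w)-E(z)E^\sharp(w).
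\end{equation}
Identity \eqref{pl} holds for every $W$ of the form $A(z)B(w)-B(z)A(w)$ that is real on $\R^2$, and it is preserved under limits. By the Christoffel--Darboux formula, $\mathcal W$ contains $(z-w)k_{n,x}(z,w)$. By \eqref{pos} it then contains, almost surely, $(z-w)k^\nu(z,w)$ in Theorem \ref{kernel}.

Setting $w=\bar z$ in \eqref{pl} shows that $|E^\sharp|<|E|$ in the upper half-plane. Differentiating at $z=w=t$ shows that $E$ has no real zeros and that $E^\sharp/E$ has strictly increasing argument on $\R$, with positive derivative. Thus
\[
\Theta_W=E^\sharp/E
\]
is analytic on the closed upper half-plane. It maps the open half-plane into the unit disk and $\R$ into $\T$, and $\Theta_W(i)=0$.

A \emph{characteristic function} of $W$ is a function $\Theta=\mathcal M\circ\Theta_W$, where $\mathcal M$ is an automorphism of the disk. For $u\in\T$ put
\[
Z(\Theta,u)=\{t\in\R:\Theta(t)=u\}.
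\]
Because the argument of $\Theta$ is strictly increasing, this configuration depends continuously on $(W,\mathcal M,u)$.

Suppose that $W$ is a constant multiple of $G^\sharp(z)G(w)-G(z)G^\sharp(w)$, where $|G^\sharp|<|G|$ in the upper half-plane. Then $G,G^\sharp$ span the same space as $E,E^\sharp$, so $G^\sharp/G$ is a characteristic function of $W$. In particular, the characteristic functions of a real translate of $W$ are the translates of those of $W$.

We call $\Theta$ \emph{centered} if $\Theta(2^ji)\to0$ as $j\to\infty$. If $W$ has a centered characteristic function, then it is unique up to a unimodular factor. By the Schwarz--Pick lemma, real translates of a centered function are centered.

\subsection{The model on the circle}

Let $\sigma$ be the probability measure on $\T$ whose Verblunsky coefficients have the law \eqref{verb}. Let $\Phi_j$ and $\varphi_j$ be its monic and orthonormal polynomials, and $\Phi_j^*$, $\varphi_j^*$ the reversed polynomials; see \cite{Si1} for the basic theory. Put $b_j(z)=z\Phi_{j-1}(z)/\Phi_{j-1}^*(z)$. The Szeg\H o recursion gives
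\begin{equation}\label{rec}
\Phi_j^*=\Phi_{j-1}^*(1-\alpha_{j-1}b_j),\qquad b_{j+1}=z\,\frac{b_j-\bar\alpha_{j-1}}{1-\alpha_{j-1}b_j} .
\end{equation}
Let $\xi$ be uniform on $\T$ and independent of everything else.

\begin{lemma}\label{kn}
(a) The solutions $z_1,\dots,z_n$ of $\xi b_n(z)=1$, taken in random order, form a $\mathrm C\beta\mathrm E_n$. Moreover, $1/|b_n'(z_k)|$ can be represented as $g_k/(g_1+\dots+g_n)$, where the $g_k$ are independent $\operatorname{Gamma}(\beta/2)$ variables, independent of the points.

(b) For $0<|\zeta|<1$ we have $\E|b_n(\zeta)|^2\le C/(n\log(1/|\zeta|))$.
\end{lemma}

\begin{proof}
(a) The probability measure $\sum_k\delta_{z_k}/|b_n'(z_k)|$ has Schur function $\xi b_n(z)/z$. By \eqref{rec} and Geronimus' theorem, its Verblunsky coefficients are
\[
-\xi\bar\alpha_{n-2},\ \dots,\ -\xi\bar\alpha_0,\ \xi .
\]
By rotation invariance these are independent and have the law considered by Killip and Nenciu. Their theorem \cite{KN} states that the corresponding measure sits on a $\mathrm C\beta\mathrm E_n$ and has independent Dirichlet$(\beta/2,\dots,\beta/2)$ weights.

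(b) For $|b|<1$, averaging over the argument of $\alpha$ gives
\[
\E\Big(1-\Big|\frac{b-\bar\alpha}{1-\alpha b}\Big|^2\Big)=\E\frac{(1-|\alpha|^2)(1-|b|^2)}{1-|\alpha b|^2}\ge1-\E|\alpha|^2-|b|^2 .
\]
Since $b_j$ is independent of $\alpha_{j-1}$, the numbers $e_j=\E|b_j(\zeta)|^2$ satisfy $e_{j+1}\le|\zeta|^2(e_j+2/(\beta j))$. We iterate from $j=\lceil n/2\rceil$, where $e_j\le|\zeta|^2$, and obtain
\[
e_n\le|\zeta|^n+\frac4{\beta n}\,\frac{|\zeta|^2}{1-|\zeta|^2}.
\]
This implies the claim.
\end{proof}

\begin{proposition}\label{model}
Let $W(z,w)=(z-w)k^{\nu_\gamma}(z,w)$. Almost surely $W$ has a centered characteristic function $\Theta$. If $\xi$ is uniform on $\T$ and independent of $\Theta$, then $Z(\Theta,\xi)$ has the law $\Sine$.
\end{proposition}

\begin{proof}
By \cite{CN} for $\beta\ge2$ and Theorem \ref{atomic} for $\beta<2$, the measure $\sigma$ has the law of the normalized circle chaos. On the interval $(-1,1)$ of angles the circle field satisfies \eqref{cov}. Also $\alpha_j\to0$ almost surely, by \eqref{verb} and the Borel--Cantelli lemma. By Proposition \ref{chaos}, the circle case of Theorem \ref{kernel} applies to almost every $\sigma$. Let $x$ be uniform on $[-1/2,1/2]$ and independent of $\sigma$. Averaging over $\sigma$, we get
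\[
W_n(z,w):=\frac n\pi\sin\frac{\pi(z-w)}n\;k_{n,x}(z,w)\ \Rightarrow\ W .
\]
The Christoffel--Darboux formula on the circle shows that $W_n$ is a constant multiple of $G^\sharp(z)G(w)-G(z)G^\sharp(w)$, where
\[
G(z)=e^{-in\theta/2}\varphi_{n-1}^*(e^{i\theta}),\qquad\theta=x+2\pi z/n .
\]
So $W_n\in\mathcal W$, and $\Theta_n(z)=G^\sharp(z)/G(z)=b_n(e^{i\theta})$ is a characteristic function of $W_n$. Write $\Theta_n=\mathcal M_n\circ\Theta_{W_n}$.

Lemma \ref{kn}(b) gives $\E|\Theta_n(iy)|^2\le C/y$. The hyperbolic distance from $\Theta_n(i)$ to $\Theta_n(iy)$ is at most that from $i$ to $iy$. Taking $y$ large, we see that $\mathcal M_n(0)=\Theta_n(i)$ is tight in the open disk. Hence $(W_n,\mathcal M_n)\Rightarrow(W,\mathcal M)$ along a subsequence. The function $\Theta=\mathcal M\circ\Theta_W$ satisfies $\sum_j\E|\Theta(2^ji)|^2<\infty$, so it is almost surely centered.

By continuity, $Z(\Theta_n,\xi)\Rightarrow Z(\Theta,\xi)$. By Lemma \ref{kn}(a) and rotation invariance, $Z(\Theta_n,\xi)$ is a rescaled $\mathrm C\beta\mathrm E_n$, so the limit is $\Sine$. Any other centered characteristic function differs from $\Theta$ by a unimodular factor, which is absorbed by $\xi$.
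\end{proof}

\subsection{The zeros on the line}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a realization of $M_\gamma$ for which Proposition \ref{chaos} holds. From now on $\mu$ is deterministic.

(a) Put $W_n(z,w)=(z-w)k_{n,x}(z,w)$ and $E_n=W_n(\cdot,-i)$. By the Christoffel--Darboux formula, the real polynomial $p_n(x+r_n(x)z)$ lies in the span of $E_n$ and $E_n^\sharp$. It is therefore a multiple of $E_n^\sharp-u_nE_n$ for some $u_n=u_n(x)\in\T$, so that
\[
\Xi_n(x)=Z(\Theta_{W_n},u_n).
\]
By Theorem \ref{kernel} and the compactness of $\T$, every subsequence has a further subsequence along which $(W_n,u_n)\Rightarrow(W,u_*)$, where $W$ has the law of $(z-w)k^{\nu_\gamma}(z,w)$. Along it,
\[
(W_n,\Xi_n(x))\Rightarrow(W,\Xi),\qquad\Xi=Z(\Theta_W,u_*).
\]
We must show that $\Xi$ has the law $\Sine$.

We first observe that the pair $(W,\Xi)$, with $W$ taken up to a positive factor, is stationary. Fix $t\in\R$ and let $x'=x+tr_n(x)$. Since $\omega_S$ is smooth, the law of $x'$ is within $O(1/n)$ of that of $x$ in total variation. The pair at $x'$ arises from the pair at $x$ by translating by $t$ and then dilating by $r_n(x')/r_n(x)$, which tends to $1$ uniformly. Stationarity follows in the limit.

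By Proposition \ref{model}, $W$ almost surely has centered characteristic functions. Their argument is unbounded on $\R$, because $\Sine$ has infinitely many points. So $\Xi$ is not empty, and there is exactly one centered characteristic function $\Theta$ with $\Xi=Z(\Theta,1)$. The assignment $(W,\Xi)\mapsto\Theta$ is Borel, ignores positive factors in $W$, and commutes with translations. Consequently, for each $u\in\T$ the law $\Pi_u$ of $Z(\Theta,u)$ is stationary.

Proposition \ref{model} says that the average of $\Pi_u$ over $u\in\T$ is $\Sine$. The average of $\Pi_u$ over any arc is thus a stationary law that is absolutely continuous with respect to $\Sine$. By ergodicity it equals $\Sine$. The map $u\mapsto\Pi_u$ is weakly continuous, so shrinking the arc to the point $1$ gives $\Pi_1=\Sine$. This proves (a).

(b) Denote the normalized gaps by $s_{j,n}$. Let $L(\Xi)$ be the length of the gap of $\Xi$ that contains $0$, and let $h$ be continuous with compact support in $(0,\infty)$. Only gaps of length $O(1/n)$ contribute to either side of the following formula, and $\omega_S$ is asymptotically constant on them. Hence
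\[
\frac1n\sum_{x_{j,n}\in J}h(s_{j,n})=\int_J\frac{h(L(\Xi_n(x)))}{L(\Xi_n(x))}\,\omega_S(x)\,dx+o(1).
\]
By (a), applied on all subintervals of $J$, this tends to $\E[h(L)/L]\int_J\omega_S$, where $L=L(\Sine)$. By Palm inversion, $\E[h(L)/L]$ is the integral of $h$ against the gap distribution of $\Sine$, which is a probability measure. By regularity, $J$ contains $n\int_J\omega_S+o(n)$ zeros. This proves (b).

It remains to prove the last assertion. Summing \eqref{dm} over dyadic scales shows that $\log M_\gamma(I(\cdot,r))$ has $L^4(S)$ norm at most $C\log(1/r)$ for small $r$. An interval $I(y,2r)\subset S$ contains $I(x,r)$ for every $x\in I(y,r)$. Therefore
\[
\mu(I(y,2r))\ge\exp\big(-Cr^{-1/4}\log(1/r)\big).
\]
By Markov's inequality, a polynomial $P$ of degree $n$ satisfies $|P|\ge\frac12\max_S|P|$ on a subinterval of $S$ of length $cn^{-2}$. So $\max_S|P|\le e^{C\sqrt n\log n}\|P\|_{L^2(\mu)}$, which implies regularity \cite[Theorem 3.2.3]{ST}.
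\end{proof}

\section{Verblunsky coefficients of the atomic chaos}\label{s5}

In this section $0<\beta<2$. From the earlier sections we use only \eqref{rec} and Lemma \ref{kn}, and we keep their notation. We have to show that $\sigma$ has the law of the normalized dual chaos. We approximate $\sigma$ by quadrature measures and find that their weights are heavy-tailed multiples of the weights of a discrete version of $M_{\sqrt\beta}$.

Let $m$ be normalized arc length on $\T$, let $X$ be the circle field, and put $C_z=-\log|z-\cdot|$. Let $M=M_{\sqrt\beta}$, built on $m$. This chaos is subcritical, and $\sqrt\beta=2/\gamma$. We regard fields as points of $\C^{\mathbb N}$ through their Fourier coefficients. The measure $M$ has no atoms, and the Girsanov formula for chaos \cite{BP}, used once and twice, gives for $F\ge0$
\begin{align}
\E\int F(z,X)\,dM&=\int\E F\big(z,X+\sqrt\beta\,C_z\big)\,dm,\label{g1}\\
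\E\iint F(z,z',X)\,dM\,dM&=\iint\frac{\E F\big(z,z',X+\sqrt\beta\,(C_z+C_{z'})\big)}{|z-z'|^\beta}\,dm\,dm.\label{g2}
\end{align}

Let $\mathcal C_n=\{z_1,\dots,z_n\}$ be the $\mathrm C\beta\mathrm E_n$ of Lemma \ref{kn}, and put
\begin{equation}\label{chi}
\chi_n(z)=\prod_{k=1}^n(1-z\bar z_k)=\Phi_{n-1}^*(z)\,(1-\xi b_n(z)),\qquad X_n=\sqrt\beta\sum_{k=1}^nC_{z_k}.
\end{equation}
For smooth real $f$ with mean zero, $\sum_kf(z_k)$ converges to a centered Gaussian variable of variance $\frac4\beta\sum_{j\ge1}j|\hat f_j|^2$, see \cite{Jo,La}. In particular $X_n\Rightarrow X$. The martingale argument in the next lemma is taken from \cite{CN}.

\begin{lemma}\label{mom}
For $s>-1$ and $|\zeta|<1$ we have $\E|\chi_n(\zeta)|^s\le C_s(1-|\zeta|)^{-s^2/(2\beta)}$. For $|z|=1$ we have $\E\log^2|\chi_n(z)|=O(\log n)$.
\end{lemma}

\begin{proof}
By \eqref{rec} and rotation invariance, $\log|\Phi_j^*(\zeta)|$ is a martingale for $|\zeta|\le1$. Its increments have second moments at most $\E|\alpha_{j-1}|^2\,\E|b_j(\zeta)|^2$. Together with \eqref{chi} this gives the second claim.

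For $|\zeta|<1$, Lemma \ref{kn}(b) shows that the martingale is bounded in $L^2$ and that $b_n(\zeta)\to0$ in probability. So $\log|\chi_n(\zeta)|$ has the same limit $L$ as the martingale. By the central limit theorem above, $L$ is centered Gaussian with variance $-\beta^{-1}\log(1-|\zeta|^2)$. Jensen's inequality gives
\[
\E|\Phi_j^*(\zeta)|^s\le\E e^{sL}=(1-|\zeta|^2)^{-s^2/(2\beta)}.
\]
Finally, the mean of $|1-\xi b|^s$ is bounded uniformly for $|b|\le1$ when $s>-1$.
\end{proof}

The normalizing constant of $\mathrm C\beta\mathrm E_n$ with respect to $m^{\otimes n}$ is $Z_n=\Gamma(1+n\beta/2)/\Gamma(1+\beta/2)^n$. Define
\[
Y_n=c_n\sum_{k=1}^n|\chi_n'(z_k)|^{-\beta}\delta_{z_k},\qquad c_n=\frac{Z_n}{nZ_{n-1}}\sim Cn^{\beta/2-1}.
\]

\begin{lemma}\label{Y}
We have $Y_n\Rightarrow M$, and the largest atom of $Y_n$ tends to zero in probability.
\end{lemma}

\begin{proof}
The factor $|\chi_n'(z_k)|^{-\beta}=\prod_{l\ne k}|z_k-z_l|^{-\beta}$ cancels the interaction of $z_k$ with the other points. This gives, for $F\ge0$, the exact identities
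\begin{align}
\E\int F(z,\mathcal C_n)\,dY_n&=\int\E F\big(z,\mathcal C_{n-1}\cup\{z\}\big)\,dm,\label{p1}\\
\E\iint_{z\ne z'}F(z,z',\mathcal C_n)\,dY_n\,dY_n&=\frac{c_n}{c_{n-1}}\iint\frac{\E F\big(z,z',\mathcal C_{n-2}\cup\{z,z'\}\big)}{|z-z'|^\beta}\,dm\,dm.\label{p2}
\end{align}

\emph{Step 1: small arcs.} Let $I(z,r)$ now denote the arc of radius $r\le1/2$ about $z$, and let $\zeta=(1-r)z$. By \eqref{p1} and Lemma \ref{mom},
\[
\E\big[Y_n(I(z,r))\,|\chi_n(\zeta)|^\beta\big]=\E|\chi_{n-1}(\zeta)|^\beta\int_{I(z,r)}|1-\zeta\bar z'|^\beta\,dm(z')\le Cr^{1+\beta/2}.
\]
For small $p>0$, H\"older's inequality and Lemma \ref{mom} with $s=-\beta p/(1-p)$ give
\[
\E\,Y_n(I(z,r))^p\le Cr^{\,p(1+\beta/2)-\beta p^2/(2(1-p))}.
\]
Since $\beta<2$, we can fix $p\in(0,1)$ so small that the exponent equals $p\beta+c$ with $c>0$. Summing over dyadic arcs, we obtain, uniformly in $n$ and $z$,
\begin{equation}\label{small}
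\E\Big(\int_{I(z,\varepsilon)}|z-z'|^{-\beta}\,dY_n(z')\Big)^p\le C\varepsilon^c .
\end{equation}

\emph{Step 2: uniform integrability and absence of atoms.} Let $\mathbb Q_n$ be the law of $(z,\mathcal C_n)$ defined by the left side of \eqref{p1}. Under $\mathbb Q_n$ the point $z$ is uniform, the other points form an independent $\mathrm C\beta\mathrm E_{n-1}$, and
\[
Y_n=c_n|\chi_{n-1}(z)|^{-\beta}\delta_z+\frac{c_n}{c_{n-1}}\,|z-\cdot|^{-\beta}\,Y_{n-1}.
\]
The coefficient of $\delta_z$ tends to zero in probability, by Lemma \ref{mom} and because $\beta<2$. By \eqref{small} and $\E Y_{n-1}(\T)=1$, the total mass $Y_n(\T)$ is therefore tight under $\mathbb Q_n$. This says exactly that $Y_n(\T)$ is uniformly integrable under the original law. In the same way, for every $\delta>0$,
\[
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\mathbb Q_n\big(Y_n(I(z,\varepsilon))>\delta\big)=0 .
\]
The probability that some arc of length $\varepsilon$ has $Y_n$-mass greater than $\delta$ is at most $\delta^{-1}\mathbb Q_n(Y_n(I(z,\varepsilon))>\delta)$. So the largest atom of $Y_n$ tends to zero, and every limit of $Y_n$ in distribution has no atoms.

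\emph{Step 3: identification.} Let $(X_n,Y_n)\Rightarrow(X,Y)$ along a subsequence, and let $M$ be the chaos of this $X$. Adding a point $z$ to the configuration adds $\sqrt\beta\,C_z$ to the field. By uniform integrability we may pass to the limit in \eqref{p1} for bounded continuous functions of $z$ and the field. Comparison with \eqref{g1} gives
\[
\E[Y\mid X]=M .
\]
Next, apply \eqref{p2} to bounded continuous $F\ge0$ vanishing near the diagonal. Fatou's lemma and \eqref{g2} give $\E\iint F\,dY\,dY\le\E\iint F\,dM\,dM$. Since $Y$ has no atoms, this inequality extends to all Borel $F(z,z',X)\ge0$. Thus, for continuous $f\ge0$,
\[
\E\Big[\Big(\int f\,dY\Big)^2\,\Big|\,X\Big]\le\Big(\int f\,dM\Big)^2 .
\]
The conditional variance of $\int f\,dY$ vanishes, so $Y=M$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{atomic}]
Let $\sigma_n$ be the Szeg\H o quadrature measure with Verblunsky coefficients $\alpha_0,\dots,\alpha_{n-2},\xi$. It has the same moments as $\sigma$ up to order $n-1$, so $\sigma_n\to\sigma$ weakly. Its nodes are the points $z_k$. By the Christoffel--Darboux formula its weights are
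\[
\sigma_n(\{z_k\})=\Big(\sum_{j<n}|\varphi_j(z_k)|^2\Big)^{-1}=\frac1{|\varphi_{n-1}^*(z_k)|^2\,|b_n'(z_k)|} .
\]
By \eqref{chi} we have $|\chi_n'(z_k)|=|\Phi_{n-1}^*(z_k)|\,|b_n'(z_k)|$. Lemma \ref{kn}(a) now shows that these weights are proportional to $g_k^{-1}|\chi_n'(z_k)|^{-2}$. In other words, $\sigma_n$ is the normalization of
\[
N_n=\sum_{k=1}^ng_k^{-1}\,Y_n(\{z_k\})^{2/\beta}\,\delta_{z_k},
\]
where the $g_k$ are independent of $Y_n$.

The tail $\mathbb P(1/g_k>t)$ is asymptotic to a constant times $t^{-\beta/2}$, and $\beta/2<1$. Hence $\E e^{-v/g_k}=1-\kappa v^{\beta/2}(1+o(1))$ as $v\to0$, for some $\kappa>0$. Conditioning on the points and using both assertions of Lemma \ref{Y}, we get for continuous $f\ge0$
\[
\E e^{-\int f\,dN_n}\longrightarrow\E\exp\Big(-\kappa\int f^{\beta/2}\,dM\Big).
\]
By \eqref{dual}, $N_n$ converges in distribution to a constant multiple of $M_\gamma$. Since $0<M_\gamma(\T)<\infty$ almost surely, $\sigma_n\Rightarrow M_\gamma/M_\gamma(\T)$. So this measure has the same law as $\sigma$.
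\end{proof}

\end{document}
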